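\documentclass[10pt]{amsart}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
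\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\coker}{coker}

\subjclass[2020]{Primary: 11G05, Secondary: 11G10, 11R34, 12F12}

\begin{document}
\title{Parity and minimal rank of elliptic curves in solvable extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Root numbers and certain quotients of Tamagawa numbers both predict points of infinite order on elliptic curves from local data. Aylward showed that the second method finds nothing that the first one misses. We prove that, under mild hypotheses, no local method can improve on parity for Artin twists with solvable image. We also strengthen Shafarevich's theorem on solvable Galois groups. Let $E/\Q$ have no rational isogeny of prime degree, and let $G$ be any finite solvable group. There are infinitely many $G$-extensions $F/\Q$ such that each non-trivial irreducible representation of $G$ occurs in $E(F)\otimes\C$ at most once, and only if it is orthogonal. If Tate--Shafarevich groups are finite, the multiplicities are exactly those dictated by parity, and $E(F)=E(\Q)$ when $E$ has even rank. The underlying theorem on Selmer groups is unconditional and applies to abelian varieties over number fields.
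\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E$ be an elliptic curve over a number field $K$, and let $F/K$ be a Galois extension with group $G$. For a self-dual representation $\rho$ of $G$, the parity conjecture for twists asserts that
$$(-1)^{\langle\rho,E(F)_\C\rangle}=w(E/K,\rho),\qquad E(F)_\C=E(F)\otimes_\Z\C.$$
The root number on the right is a product of local signs. A local calculation can therefore predict that $\rho$ occurs in the Mordell--Weil group.

Dokchitser, Evans and Wiersema \cite{DEW} found a second local criterion for positive rank, in terms of Tamagawa numbers, and noted that they knew of no example in which it goes beyond parity. Aylward \cite{Ay}, who calls it the \emph{norm relations test}, proved that there is no such example among curves that are semistable above $2$ and $3$. This settles the matter for one test. It leaves open whether some other local condition, or the structure of $G$ itself, can force more points than parity does.

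To rule this out one has to construct extensions over which the rank is no larger than parity requires. We do so for all solvable groups. Our hypothesis on an abelian variety $A/K$ and a prime $\ell$ is the following.
\begin{equation}\label{H}
\text{Some element of $G_{K(\mu_\ell)}$ fixes no non-zero point of $A[\ell]$.}\tag{$\mathrm H_\ell$}
\end{equation}
For an elliptic curve this says that $E(K(\mu_\ell))[\ell]=0$. Over $\Q$ it holds whenever $E$ has no rational $\ell$-isogeny (Remark \ref{rem:H}).

\begin{theorem}[Theorem \ref{thm:solvable}]\label{intro:solvable}
Let $G$ be a finite solvable group, and let $E/K$ be an elliptic curve satisfying \eqref{H} for every $\ell$ dividing $|G|$. There are infinitely many Galois extensions $F/K$ with group $G$ such that every non-trivial irreducible representation $\rho$ of $G$ satisfies
$$\langle\rho,E(F)_\C\rangle\le\begin{cases}1&\text{if $\rho$ is orthogonal,}\\0&\text{otherwise.}\end{cases}$$
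Suppose in addition that $E$ has finite Tate--Shafarevich group over all solvable Galois extensions of $K$. Then one can arrange that $\rho$ occurs precisely when it is self-dual and both $\dim\rho$ and $\rk E/K$ are odd, and that $E(F)=E(K)$ if $\rk E/K$ is even.
\end{theorem}

There is no assumption on the rank of $E/K$ or on the size of its Selmer groups. The conclusion $E(F)=E(K)$ is unconditional if $G$ has a normal Sylow $2$-subgroup and the $2^\infty$-Selmer rank of $E/K$ is even. It is unconditional for all solvable $G$ if $E$ has complex multiplication over $K$.

\begin{example}
The curve $y^2+y=x^3-x$ has rank $1$ over $\Q$. It has rank at most $10$ over infinitely many $S_4$-extensions, and rank exactly $8$ over infinitely many if Tate--Shafarevich groups are finite. The curve $y^2+y=x^3+x^2-2x$ has rank $2$. Unconditionally, it acquires no new points in infinitely many extensions of $\Q$ with group $\mathrm{SL}_2(\F_3)$, or with any prescribed non-trivial nilpotent group.
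\end{example}

\subsection{Local tests for positive rank}
Our second result allows arbitrary local behaviour.

\begin{theorem}[Theorem \ref{thm:local}]\label{intro:local}
Let $F_0/K$ be a Galois extension with any finite group $G$, and let $N\ne1$ be a nilpotent normal subgroup of $G$. For each $\ell$ dividing $|N|$, suppose that $E/K$ satisfies \eqref{H} and that $F_0\cap K(E[\ell^\infty])=K$. Let $S$ be a finite set of places. There are infinitely many $G$-extensions $F/K$ such that
\begin{enumerate}
\item $F$ and $F_0$ have the same local behaviour on $S$ and the same twisted root numbers;
\item every irreducible representation of $G$ that is non-trivial on $N$ occurs in $E(F)_\C$ at most once, and only if it is orthogonal.
\end{enumerate}
\end{theorem}

For a non-trivial irreducible Artin representation $\rho$ with solvable image $G$, one can take $N$ to be the Fitting subgroup of $G$. Consider any criterion whose input is $E$, the pair $(G,\rho)$, and the local behaviour of the extension at finitely many places. Under the hypotheses of the theorem, no such criterion can show that $\rho$ occurs twice, or that $\rho$ occurs at all when it is not orthogonal. Granting the parity conjecture for twists, it can show that $\rho$ occurs only when $w(E/K,\rho)=-1$.

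\begin{example}
The running example of \cite{Ay} is a dihedral extension $F_0/\Q$ of degree $42$ for which the norm relations test predicts positive rank. Take $N=C_{21}$, and let $S$ contain the bad primes of $E$. Under the above hypotheses at $3$ and $7$, we obtain infinitely many dihedral fields with the same quotient of Tamagawa numbers, over which each two-dimensional irreducible representation occurs at most once.
\end{example}

\subsection{Selmer groups and embedding problems}
Both theorems follow from Theorem \ref{thm:main}. It starts from an embedding problem whose kernel is an $\ell$-group, together with one solution, which need not be surjective. It produces a surjective solution with the same local behaviour, and determines the new part of the $\ell$-adic Selmer group over it exactly.

Earlier results in this direction concern special groups. Mazur and Rubin \cite{MR} treat cyclic $\ell$-groups, for $\ell$ in a set of positive density. Smith \cite{Sm} determines the distribution of $\ell^\infty$-Selmer ranks in twists of prime degree $\ell$, under technical hypotheses. Kriz and Nordentoft \cite{KN} and Fischer and Nordentoft \cite{FN} treat abelian extensions of $\Q$ by means of $L$-functions. Pathak and Ray \cite{PR1,PR2} treat certain metabelian groups and $\ell$-groups, starting from a Selmer group that already vanishes.

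Several ideas in the proof come from these and other sources. We solve embedding problems by Shafarevich's shrinking method, following the account of Schmidt and Wingberg \cite{SW}, and Lemma \ref{lem:kummer} is a variant of their Theorem 13. The primes at which we allow ramification are the silent primes of \cite{MR}; families of characters ramified at many such primes also underlie \cite{KN}. The control of higher descents on a grid of twists, through Frobenius elements that are iterated commutators, is due to Smith \cite{Sm}. Demeio \cite{De} uses grids for a different purpose in his work on the Grunwald problem for solvable groups.

The main new step is Theorem \ref{thm:twist}. It lowers Selmer ranks by twists that keep later embedding problems solvable, and it places no condition on the reduction of $\rho$ modulo $\ell$. We lift the twisting characters to characters of large $\ell$-power order, and make the Selmer complex constant to high order in the resulting family. Its first variation, an analogue of a derived height \cite{BD}, is then forced to be non-zero. When $\ell=2$ the two leading terms could cancel. The functional equation of the family prevents this.

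\begin{remark}
We construct no points of infinite order, so all our lower bounds for Mordell--Weil ranks are conditional. We do not remove \eqref{H}, and we say nothing about representations that are trivial on the solvable radical of $G$.
\end{remark}

\subsection{Layout}
Section 2 collects the tools: polynomial maps on cubes, auxiliary Kummer classes and Selmer complexes. Section 3 proves the main theorem on Selmer groups, and Section 4 applies it to Mordell--Weil groups. Two constructions with auxiliary primes are carried out in the appendices.

\subsection{Notation}
For a place $\fp$ of $K$, we write $G_\fp\supset I_\fp$ for decomposition and inertia subgroups of the absolute Galois group $G_K$. We write $G_\Sigma$ for the Galois group of the maximal extension of $K$ unramified outside $\Sigma$. Homomorphisms and cochains are continuous. We use class field theory and Poitou--Tate duality as in \cite[Ch.~VIII]{NSW}, and fix an isomorphism $\overline\Q_\ell\simeq\C$ and a generator of $\Z_\ell(1)$.

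Outside Section 4, $A/K$ is a fixed non-zero abelian variety and $\ell$ is a prime satisfying \eqref{H}. In the table below, $\phi\colon G_K\to\Gamma$ is a homomorphism to a finite group.

\medskip
\begin{tabular}{lp{0.74\textwidth}}
$\cG$ & $\Gal(K(A[\ell^\infty])/K)$,\\
$\cE,\cO,\lambda$ & a sufficiently large finite extension of $\Q_\ell$, its integers, a uniformiser,\\
$W=U\otimes\rho$ & a \emph{constituent}: $U$ is an absolutely irreducible summand of $V_\ell A\otimes\cE$ and $\rho$ is an absolutely irreducible representation of $\Gamma$,\\
$W_\phi$ & $W$ as a representation of $G_K$, through $G_K\to\cG\times\Gamma$,\\
$s(W,\phi)$ & the dimension of the Bloch--Kato Selmer group $H^1_f(K,W_\phi)$ \cite{BK}.
\end{tabular}
\medskip

By Faltings \cite{Fa}, $V_\ell A$ is semisimple. The set of constituents is stable under $W\mapsto W^*(1)$. We call $W$ \emph{symplectic} if it has a non-zero $\cG\times\Gamma$-equivariant alternating pairing with values in $\cE(1)$. We say that $\phi$ is \emph{minimal for $W$} if $s(W,\phi)=0$, or if $W$ is symplectic and $s(W,\phi)=1$. We call $\phi$ \emph{independent} if $\ker\phi$ surjects onto $\cG$. A finite set of places is \emph{suitable} for $\phi$ if it contains the places above $\ell\infty$, the bad places of $A$ and the places where $\phi$ ramifies.

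\section{Polynomial maps, Kummer classes and Selmer complexes}

\subsection{Polynomial maps}
A map from $\{0,1\}^r$ to an abelian group has \emph{degree at most $d$} if it has the form $x\mapsto\sum_{|I|\le d}x^Ib_I$, where $x^I=\prod_{i\in I}x_i$. The first lemma is a form of Warning's theorem.

\begin{lemma}\label{lem:warning}
Let $B$ be a finite abelian $\ell$-group, and let $P\colon\{0,1\}^r\to B$ have degree at most $d$, with $P(0)=0$. Then $P$ vanishes on a proportion at least $2^{-d|B|}$ of $\{0,1\}^r$.
\end{lemma}

\begin{proof}
In the group ring $\F_\ell[B]$ we have $[P(x)]=\prod_I\big(1+x^I([b_I]-1)\big)$. The $|B|$-th power of the augmentation ideal is zero. Hence the coefficient of the identity, which is the indicator function of the zero set, has degree at most $d|B|$. It is non-zero, so we may choose a monomial of maximal degree in it. However the variables outside this monomial are fixed, the function remains non-zero.
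\end{proof}

\begin{lemma}\label{lem:box}
Fix $B$ as above, $k\ge1$, and a non-zero element $b$ of a finite abelian group $B'$. The following holds for all large $r$. Let $P$ and $f$ be maps of variables $x_{ij}\in\{0,1\}$, $1\le i\le r$, $1\le j\le k$, with values in $B$ and $B'$ respectively. Suppose that
\begin{enumerate}
\item $P$ has degree at most $k-1$ and $P(0)=0$;
\item $f$ has degree at most $k$, and its coefficient of $x_{i_11}\cdots x_{i_kk}$ is $\pm b$ if $i_1=\dots=i_k$, and is $0$ otherwise.
\end{enumerate}
Then there is an $x$ with $P(x)=0$ and $f(x)\ne0$.
\end{lemma}

\begin{proof}
Choose a character $\chi$ of $B'$ with $\chi(b)\ne1$, and let $\mu$ be any character of $B$. We use the usual box norm estimate: apply the Cauchy--Schwarz inequality once for each of the $k$ columns of variables. The resulting $k$-fold difference kills every monomial that misses a column. Writing $\mathbb E$ for the average, we get
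$$\big|\mathbb E_x\,\chi(f(x))\mu(P(x))\big|^{2^k}\le\mathbb E_{x,x'}\,\chi\Big(\sum_i\pm b\prod_j(x_{ij}-x'_{ij})\Big)=\big(1-2^{-k}(1-\operatorname{Re}\chi(b))\big)^r.$$
Averaging over $\mu$ shows that $\mathbb E_x\,\chi(f(x))1_{P(x)=0}$ tends to $0$ with $r$, uniformly in $P$ and $f$. If $f$ vanished wherever $P$ does, this would contradict Lemma \ref{lem:warning}.
\end{proof}

\subsection{Silent places and Kummer classes}
Let $\sigma\in\cG$ be the prime-to-$\ell$ part of an element as in \eqref{H}. It acts trivially on $\mu_{\ell^\infty}$, and $\sigma-1$ is invertible on $T_\ell A$. For an independent $\phi$, we let $\tilde\sigma\in\ker\phi$ denote a lift of $\sigma$ whose order, as a supernatural number, is prime to $\ell$.

\begin{remark}\label{rem:H}
For an elliptic curve, $G_{K(\mu_\ell)}$ acts on $E[\ell]$ through a subgroup of $\mathrm{SL}_2(\F_\ell)$. If \eqref{H} fails, this subgroup consists of unipotent elements, so it is an $\ell$-group and has a non-zero fixed vector. The converse is clear. The space of fixed vectors is $G_K$-stable. If it is all of $E[\ell]$ and $K=\Q$, then $G_\Q$ acts through an abelian group. It then preserves the eigenlines of complex conjugation for odd $\ell$, and acts trivially for $\ell=2$. So over $\Q$ the failure of \eqref{H} always gives an $\ell$-isogeny.
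\end{remark}

\begin{definition}
A finite place $\fp$ of good reduction is \emph{silent} if $N\fp\equiv1\bmod\ell$ and $A(K_\fp)[\ell]=0$. Given a normal $\ell$-subgroup $Q$ of $\Gamma$ and $e\ge1$, we call $\fp$ a \emph{Scholz place} of level $e$ for $(\phi,Q)$ if it is silent, $N\fp\equiv1\bmod\ell^e$, and $\phi(G_\fp)=\phi(I_\fp)\subset Q$.
\end{definition}

\begin{lemma}\label{lem:witness}
Let $\phi\colon G_K\to\Gamma$ be independent.
\begin{enumerate}
\item There is a finite set of places, split completely for $\phi$, such that any homomorphism from $G_K$ to a finite group that splits completely at these places is independent.
\item If $\phi$ is surjective, there is a finite set of places such that any $\phi'\colon G_K\to\Gamma$ that is locally conjugate to $\phi$ at these places is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
A subgroup of a finite group that meets every conjugacy class is the whole group. With Chebotarev's theorem this gives (2). For (1), apply the same argument to the quotient of $\cG$ by its Frattini subgroup. This quotient is finite because $\cG$ is a compact $\ell$-adic Lie group \cite[\S10.6]{Se}.
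\end{proof}

Let $L/K$ be a totally complex finite Galois extension containing $\mu_{\ell^m}$. Let $\Sigma$ be a finite set of places of $K$ containing those above $\ell\infty$ and those ramified in $L$. Write $L_\Sigma$ for the maximal abelian extension of $L$ of exponent dividing $\ell^m$ that is unramified outside $\Sigma$. For $\alpha\in L^\times$, let $\kappa_\alpha\colon G_L\to\Z/\ell^m$ be its Kummer character.

\begin{lemma}\label{lem:kummer}
Let $u=(u_w)$ be a family of local units at the places of $L$ above $\Sigma$, with $u_w=1$ above $\ell\infty$ and above the places ramified in $L/K$. Let $\Omega\supset L_\Sigma$ be a finite Galois extension of $K$, and let $\gamma\in G_L$ restrict to $\rec(u)^{-1}$ on $L_\Sigma$. Then there are $\alpha\in L^\times$ and primes $\fq_0,\dots,\fq_{\ell^m}$ of $L$ with the following properties.
\begin{enumerate}
\item The $\fq_i$ lie over distinct places outside $\Sigma$ that split completely in $L$. Each is unramified in $\Omega$, with Frobenius conjugate to $\gamma$ in $\Gal(\Omega/L)$.
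\item Modulo $\ell^m$-th powers, $\alpha$ equals $u$ above $\Sigma$ and has divisor $\sum_i\fq_i$ away from $\Sigma$.
\item For $1\ne g\in\Gal(L/K)$, the element $g\alpha$ is an $\ell$-th power at every $\fq_i$.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{app:kummer}. The point of (3) is as follows. Let $V$ be an $\F_\ell[\Gal(L/K)]$-module and $v\in V$. Then
$$\xi(\alpha,v)=\Cor_{L/K}(\kappa_\alpha\otimes v)\in H^1(K,V)$$
restricts to $\kappa_\alpha\otimes v$ on a decomposition group at $\fq_i$. So that group and its inertia subgroup have the same image $\langle v\rangle$. The class is unramified at all other places outside $\Sigma$, and trivial at each place of $\Sigma$ above which $u=1$.

\subsection{Selmer complexes}

\begin{lemma}\label{lem:dual}
If $\phi$ is surjective, then $s(W,\phi)=s(W^*(1),\phi)$ for every constituent $W$.
\end{lemma}

\begin{proof}
Let $F$ be the field cut out by $\phi$, and let $A'$ be the Weil restriction of $A/F$ to $\Q$. By \cite{Fa}, $\Ind_K^\Q W_\phi$ is cut out of $V_\ell A'\otimes\cE$ by an idempotent $\pi\in\End(A')\otimes\cE$. Neither $W_\phi$ nor its dual twist has invariants. By the Euler characteristic formula \cite[II.2.2]{FP}, the difference of the two dimensions is therefore
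$$\dim\pi(\operatorname{Lie}A'\otimes\cE)-\dim\pi\big(H_1(A'(\C),\Q)^+\otimes\cE\big).$$
The $\End(A')\otimes\Q$-modules $\operatorname{Lie}A'$ and $H_1(A'(\C),\Q)^+$ become isomorphic over $\mathbb R$, so they are isomorphic.
\end{proof}

Let $\phi$ be independent and $S$ suitable for $\phi$. Let $\cL$ be a $G_K$-stable $\cO$-lattice in a finite sum $X$ of representations $W_\phi$. For $\fp\in S$, let $H^1_f(K_\fp,\cL)$ be the preimage of $H^1_f(K_\fp,X)$. Choose a finite free $\cO$-module $Y_\fp$ and a map $Y_\fp\to Z^1(G_\fp,\cL)$ whose image in cohomology is $H^1_f(K_\fp,\cL)$.

\begin{definition}
Let $R$ be a commutative local $\cO$-algebra, finite and free over $\cO$, with an augmentation $R\to\cO$. A \emph{deformation} of $\cL$ is a lift $\cM$ of $\cL$ to a representation of $G_K$ on a free $R$-module, with $G_\fp$-isomorphisms $\cM\simeq\cL\otimes R$ lifting the identity for $\fp\in S$. We require $\cM$ to be unramified outside a finite set $\Sigma\supset S$ such that the places of $\Sigma\setminus S$ are silent and split completely for $\phi$.
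\end{definition}

For a finitely generated $R$-module $B$, put $M=\cM\otimes_RB$ and define, following \cite{Ne},
$$\cC(B)=\operatorname{Cone}\Big(C^\bullet(G_\Sigma,M)\oplus\bigoplus_{\fp\in S}(Y_\fp\otimes B)[-1]\longrightarrow\bigoplus_{\fp\in\Sigma}C^\bullet(G_\fp,M)\Big)[-1].$$
We write $\tilde H^i(B)$ for its cohomology.

\begin{proposition}\label{prop:complex}
\
\begin{enumerate}
\item The groups $\tilde H^i(B)$ do not depend on the choice of $\Sigma$ outside which $M$ is unramified. There is a map $D\colon P^1\to P^2$ of finite free $R$-modules such that $\cC(B)\simeq[P^1\to P^2]\otimes_RB$, in degrees $1$ and $2$. In suitable bases, $D$ reduces under the augmentation to a matrix $D_0$ that depends only on $\cL$, $S$ and the $Y_\fp$.
\item For an $\cO$-algebra map $x\colon R\to\cO$, the module $\coker x(D)$ is Pontryagin dual to the Bloch--Kato Selmer group of $\Hom(\cM\otimes_x\cO,\mu_{\ell^\infty})$.
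\item Let $\iota$ be an $\cO$-linear involution of $R$, possibly trivial. Suppose that $\cM$ has an equivariant Hermitian pairing to $R(1)$ which, at each $\fp\in S$, is the sesquilinear extension of a symmetric pairing on $\cL$. Then the cup product is induced by a sesquilinear map $\beta\colon P^2\times P^1\to R$, and there is a sesquilinear map $h\colon P^2\times P^2\to R$ with
\begin{equation}\label{eq:sym}
\beta(Dy,y')=\iota\beta(Dy',y)+h(Dy,Dy')\qquad(y,y'\in P^1).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
At $\fp\in\Sigma\setminus S$, the module $\cL/\lambda$ is unramified, and Frobenius has no eigenvalue $1$ on it or on its Tate twists. By d\'evissage $C^\bullet(G_\fp,M)$ is acyclic. If $M$ is unramified at $\fp$, allowing ramification there changes global cohomology only by the cohomology of the residue field with coefficients in $M(-1)$, which also vanishes. This gives the independence of $\Sigma$.

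There is an exact triangle $R\Gamma_c(G_\Sigma,M)\to\cC(B)\to\bigoplus(Y_\fp\otimes B)[-1]$. The complex $R\Gamma_c(G_\Sigma,\cM)$ is perfect and commutes with base change, including for $\ell=2$ \cite[\S\S4--5]{Fl2}. For $\cL/\lambda$ its cohomology lies in degrees $1$ and $2$, because $\tilde\sigma$ fixes no non-zero vector of the Cartier dual. So a minimal free model of $\cC(R)$ has the stated form. It reduces to a minimal model of $\cC(\cO)$, which is unique up to isomorphism. This proves (1). Part (2) is Poitou--Tate duality, together with the local duality of the groups $H^1_f$ \cite[Proposition 3.8]{BK}.

For (3) we use the cup product of \cite[Ch.~6]{Ne}. Each $Y_\fp$ is isotropic in cohomology, so the cup products of global and local cochains map $\cC(R)\otimes\cC(R)^\iota$ to
$$\operatorname{Cone}\Big(C^\bullet(G_\Sigma,R(1))\to\bigoplus_{\fp\in\Sigma}\tau_{\ge2}C^\bullet(G_\fp,R(1))\Big)[-1].$$
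As $\Sigma$ contains the real places, this complex has no cohomology above degree $3$. The sum of the local invariants maps it to $R[-3]$. The standard homotopy for graded commutativity commutes with restriction. On $Y_\fp\otimes Y_\fp$ it takes values in degree $1$, so it vanishes after truncation. The resulting pairing is therefore graded Hermitian up to homotopy. Represent it by a chain map $\cup$ on the free model, and put $\beta(z,y)=z\cup y$. The chain map property gives $Dy\cup y'=y\cup Dy'$, and the homotopy gives $y\cup Dy'=\iota(Dy'\cup y)+h(Dy,Dy')$.
\end{proof}

\section{Selmer groups and embedding problems}

The aim of this section is the following theorem.

\begin{theorem}\label{thm:main}
Let $A/K$ satisfy \eqref{H}. Let $Q$ be a normal $\ell$-subgroup of a finite group $G$, and let $\phi_0\colon G_K\to G$ be independent, with $Q\cdot\phi_0(G_K)=G$. Let $S$ be suitable for $\phi_0$. Then there is an independent surjection $\phi\colon G_K\to G$ such that
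\begin{enumerate}
\item $\phi\equiv\phi_0\bmod Q$, and $\phi$ is $Q$-conjugate to $\phi_0$ on $G_\fp$ for each $\fp\in S$;
\item every place outside $S$ at which $\phi$ ramifies is a Scholz place of level $2$ for $(\phi,Q)$;
\item for each constituent $W=U\otimes\rho$ with $\rho$ non-trivial on $Q$,
$$s(W,\phi)=\begin{cases}1&\text{if $W$ is symplectic and $s(W,\phi_0)$ is odd,}\\0&\text{otherwise.}\end{cases}$$
\end{enumerate}
\end{theorem}

We deduce it from a result on elementary abelian kernels, which is proved in \S\S\ref{sec:setup}--\ref{sec:drop}.

\begin{theorem}\label{thm:twist}
Let $V$ be an elementary abelian normal $\ell$-subgroup of $\Gamma$. Let $\phi\colon G_K\to\Gamma$ be an independent surjection, $S$ a suitable set and $e\ge1$. There is a cocycle $\xi\in Z^1(G_K,V)$ such that
\begin{enumerate}
\item the class of $\xi$ is trivial at each place of $S$, the homomorphism $\xi\phi$ is an independent surjection, and outside $S$ it ramifies only at Scholz places of level $e$ for $(\xi\phi,V)$;
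\item $\xi\phi$ is minimal for every constituent $U\otimes\rho$ with $\rho$ non-trivial on $V$.
\end{enumerate}
\end{theorem}

\subsection{Shrinking}
We assume Theorem \ref{thm:twist} and work in the setting of Theorem \ref{thm:main}. Enlarge $S$ to contain the set given by Lemma \ref{lem:witness}(1) for $\phi_0$. Put $H=\phi_0(G_K)$, and let $F_0$ be the field cut out by $\phi_0$.

Let $\cF_n$ be the free pro-$\ell$ group on $H\times\{1,\dots,n\}$, with its natural action of $H$. Put $\cF_n^1=\cF_n$ and $\cF_n^{j+1}=(\cF_n^j)^\ell[\cF_n^j,\cF_n]$, and set
$$\Gamma_{n,j}=\cF_n/\cF_n^{j+1}\rtimes H,\qquad V_{n,j}=\cF_n^j/\cF_n^{j+1}.$$
Fix $e\ge2$ such that the corresponding series for $Q$ has $Q^{e+1}=1$. For $j\le e$, the exponent of $\cF_n/\cF_n^{j+1}$ divides $\ell^e$.

Call $\phi\colon G_K\to\Gamma_{n,j}$ a \emph{solution} if it is a surjective lift of $\phi_0$, is $\cF_n$-conjugate to $\phi_0$ at each place of $S$, and ramifies outside $S$ only at Scholz places of level $e$ for $(\phi,\cF_n/\cF_n^{j+1})$. Solutions are independent, by the choice of $S$. Call a solution \emph{minimal} if it is minimal for every $U\otimes\rho$ with $\rho$ non-trivial on $\cF_n$.

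View $\cF_{nr}$ as the free product of $r$ copies of $\cF_n$. For $x\in\{0,1\}^r$, let $\theta_x\colon\cF_{nr}\to\cF_n$ be the identity on the $i$-th copy if $x_i=1$, and trivial on it otherwise. For $x\ne0$ this is an $H$-equivariant surjection, so it carries minimal solutions to minimal solutions.

For fixed $j\ge1$, put $\tilde\Gamma_n=\Gamma_{n,j-1}\times\Gal(K(A[\ell],\mu_{\ell^e})/K)$.

\begin{lemma}[cf. {\cite[Proposition 7]{SW}}]\label{lem:shrink}
Given $n$ and $j$, there is an $r$ such that each class in $H_1(\tilde\Gamma_{nr},V_{nr,j}(-1))$ is killed by some $\theta_x$ with $x\ne0$.
\end{lemma}

\begin{proof}
Let $d$ be the nilpotency index of the augmentation ideal of $\F_\ell[\cF_n/\cF_n^{j+1}]$. A generator $g$ of the $i$-th copy of $\cF_n$ maps to $1+x_i([g]-1)$ in this ring. Hence $x\mapsto[\theta_x(w)]$ has degree at most $d$ for every $w\in\cF_{nr}$. So any function of a pair $(\theta_x(w),\theta_x(w'))$ with values in an $\F_\ell$-vector space has degree at most $2d$. It follows that the image of a $1$-cycle under $\theta_x$ is a map of degree at most $2d$ from $\{0,1\}^r$ to the finite group of $1$-chains of $\tilde\Gamma_n$ with coefficients in $V_{n,j}(-1)$. This map vanishes at $x=0$, and Lemma \ref{lem:warning} applies.
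\end{proof}

\begin{proposition}\label{prop:solutions}
Minimal solutions exist for all $n$ and all $0\le j\le e$.
\end{proposition}

\begin{proof}
We use induction on $j$, starting from $\phi_0$. Write $V=V_{n,j}$. It suffices to find a solution whose image in $\Gamma_{n,j-1}$ is minimal. Indeed, we can then apply Theorem \ref{thm:twist}, with $S$ enlarged by the ramified places. This does not affect the representations that are trivial on $V$.

Put $L=F_0(\mu_{\ell^e})$. Then $G_L$ acts trivially on $V$ and on $V'=\Hom(V,\mu_\ell)$. We use Lemma \ref{lem:kummer} with $m=1$, with $\Sigma$ containing $S$ and all places used so far, and with $\Omega$ containing $K(A[\ell])$ and all fields constructed so far.

For $j=1$, twist $\phi_0$ by a class $\xi(\alpha,v)$ for each $v\in V$ in turn, taking $u=1$ and $\gamma=\tilde\sigma$. The inertia groups at the new places generate $V$, so the result is a solution.

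Now let $j\ge2$. In the first two steps we start with a larger value of $n$ and reduce it by Lemma \ref{lem:shrink}. By induction there is a minimal solution $\phi\colon G_K\to\Gamma_{n,j-1}$. By independence, $G_K$ surjects onto $\tilde\Gamma_n$. Let $\mathcal P$ be the set of places outside $S$ that are unramified in $\tilde\Gamma_n$ with Frobenius class that of $\tilde\sigma$. We claim that
\begin{equation}\label{eq:inflation}
\text{a class in $H^1(K,V')$ that is trivial at almost all $\fp\in\mathcal P$ lies in $H^1(\tilde\Gamma_n,V')$.}
\end{equation}
Its restriction to $G_L$ is a homomorphism. By Chebotarev's theorem this vanishes on the coset $\tilde\sigma\ker(G_K\to\tilde\Gamma_n)$, hence on the kernel, which proves the claim. Note that the dual of $H^1(\tilde\Gamma_n,V')$ is $H_1(\tilde\Gamma_n,V(-1))$.

\emph{Step 1: a lift.} At each place, $\phi$ has a local lift to $\Gamma_{n,j}$ of the required shape. At $\fp\in S$ take a conjugate of $\phi_0$, and at any other unramified place take an unramified lift. At a Scholz place we have $\phi=g^\chi$ with $\chi\colon G_\fp\to\Z/\ell^e$ totally ramified, and we lift $g$. So the obstruction to a global lift is a locally trivial class in $H^2(K,V)$. By Poitou--Tate duality and \eqref{eq:inflation}, the group of such classes is a quotient of $H_1(\tilde\Gamma_n,V(-1))$, compatibly with the surjections $\theta_x$. After one application of Lemma \ref{lem:shrink} the obstruction vanishes. We obtain a lift $\tilde\phi\colon G_K\to\Gamma_{n,j}$.

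\emph{Step 2: the old places.} Let $S'$ be the union of $S$ and the ramified places of $\tilde\phi$. For $\fp\in S'$, let $\delta_\fp\in H^1(K_\fp,V)$ be the difference between a local lift as in Step 1 and $\tilde\phi$. The functional $y\mapsto\sum_{\fp\in S'}\inv_\fp(\delta_\fp\cup y)$ on $H^1(\tilde\Gamma_n,V')$ is an element of $H_1(\tilde\Gamma_n,V(-1))$. Apply Lemma \ref{lem:shrink} again, pushing forward $\tilde\phi$ and the local lifts. We may then assume that this functional is zero.

Only finitely many classes in $H^1(K,V')$ are unramified outside $S'$. By \eqref{eq:inflation} there is a finite set $\mathcal P_0\subset\mathcal P\setminus S'$ such that those which are trivial on $\mathcal P_0$ lie in $H^1(\tilde\Gamma_n,V')$. By Poitou--Tate duality, $(\delta_\fp)$ comes from $H^1(G_{S'\cup\mathcal P_0},V)$. After twisting by this class, $\tilde\phi$ has the required shape outside $\mathcal P_0$. It is surjective because $V$ lies in the Frattini subgroup of $\cF_n/\cF_n^{j+1}$, and it is independent by the choice of $S$.

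\emph{Step 3: the new places.} Let $\fp\in\mathcal P_0$. This place is silent and splits completely in $L$, and $\tilde\phi(G_\fp)\subset V$. Let $w$ be the place of $L$ determined by $G_\fp$, and let $\mathrm{Fr}\in G_\fp$ be a lift of Frobenius. Take a unit $u_w$ with $\kappa_{u_w}(\mathrm{Fr})=1$, and put $u=1$ at all other places.

Choose $\tau\in I_\fp$ restricting to $\rec(u)^{-1}$ on $L_\Sigma$. Then $\tilde\phi(\tau)$ lies in the Frattini subgroup of $\tilde\phi(G_{L(A[\ell])})=\cF_n/\cF_n^{j+1}$. So there is a product $\tau'$ of commutators and $\ell$-th powers in $G_{L(A[\ell])}$ with $\tilde\phi(\tau\tau')=1$. Apply Lemma \ref{lem:kummer} with $\gamma=\tilde\sigma\tau\tau'$, and twist $\tilde\phi$ by $\xi(\alpha,\tilde\phi(\mathrm{Fr})^{-1})$. The twist kills $\mathrm{Fr}$, so $\fp$ becomes a Scholz place. Nothing changes at the other places of $\Sigma$. The places below the $\fq_i$ are Scholz places, because $\tilde\phi(\gamma)=1$ and $\gamma$ acts as $\sigma$ on $A[\ell]$. Treating each $\fp\in\mathcal P_0$ in turn gives a solution.
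\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $n$ and a surjection $\pi\colon\Gamma_{n,e}\to G$ that is the identity on $H$ and maps $\cF_n$ onto $Q$. Let $\tilde\phi\colon G_K\to\Gamma_{nr,e}$ be a minimal solution, and put $\phi_x=\pi\theta_x\tilde\phi$. For $x=0$ this is $\phi_0$. For $x\ne0$ it satisfies (1) and (2) and is minimal for the constituents in (3). It remains to find $x\ne0$ such that $s(W,\phi_x)\equiv s(W,\phi_0)\bmod2$ for all symplectic $W$.

After enlarging $\cE$, each such $W$ contains two $\cG\times G$-stable lattices: a lattice $\cL$ with $Q$ acting trivially on $\cL/\lambda$, and a self-dual lattice $\cL'$. For the first, let $I$ be the augmentation ideal of $\Z_\ell[Q]$, choose $d$ with $I^d\subset\ell\Z_\ell[Q]$, and take $\sum_i\ell^{-i/d}I^i\cL_0$ for any stable lattice $\cL_0$. For the second, take a stable lattice $\cL_0$ that is maximal subject to $\cL_0\subset\cL_0^*$. Then $\lambda\cL_0^*\subset\cL_0$, and $\cL_0+\sqrt\lambda\,\cL_0^*$ is self-dual.

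Let $R$ be the ring of functions $\{0,1\}^r\to\cO$ generated over $\cO$ by $\lambda x_1,\dots,\lambda x_r$, with augmentation given by evaluation at $0$. The actions of the $\phi_x$ on $\cL$ form a deformation over $R$. Modulo $\lambda^{2t}$, every element of $R$ has degree less than $2t$. Fix a large integer $t$, and then take $r$ large. By Proposition \ref{prop:complex}(1) and Lemma \ref{lem:warning}, there is an $x\ne0$ with $x(D)\equiv D_0\bmod\lambda^{2t}$ for all $W$ at once.

Thus $\coker x(D)$ has $s(W,\phi_0)$ cyclic summands of length at least $2t$, counting the infinite ones. Its other summands have length bounded independently of $t$. The Selmer groups attached to $\cL$ and $\cL'$ admit maps in both directions whose composites are a fixed power of $\lambda$. So for large $t$, the dual of the Selmer group attached to $\cL'$ and $\phi_x$ has exactly $s(W,\phi_0)$ summands of length at least $t$.

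By Flach's generalised Cassels--Tate pairing \cite[Theorems 1 and 2]{Fl1}, the torsion of this module has a perfect skew-symmetric pairing, which is compatible with $\cO$ by functoriality. The finite summands of each length greater than $\operatorname{ord}_\lambda(2)$ therefore occur in pairs. Hence the number $s(W,\phi_x)$ of infinite summands is congruent to $s(W,\phi_0)$ modulo $2$.
\end{proof}

\subsection{Setup}\label{sec:setup}
We turn to Theorem \ref{thm:twist}. From now on, all constituents are non-trivial on $V$. They have no non-zero $V$-invariants. Among the cocycles satisfying (1), choose one for which $\sum_Ws(W,\xi\phi)$ is least. Replace $\phi$ by $\xi\phi$, and add to $S$ its ramified places and the sets given by Lemma \ref{lem:witness}. Now no twist satisfying (1) lowers the sum. We suppose that $\phi$ is not minimal for some $W$, and derive a contradiction.

By Lemma \ref{lem:dual} there are non-zero Selmer classes $c_1$ for $W$ and $c_2$ for $W^*(1)$. If $W$ is symplectic then $s(W,\phi)\ge2$, and we choose them to be linearly independent under $W\simeq W^*(1)$. Let $c\colon G_K\to W\oplus W^*(1)$ be the cocycle representing $(c_1,c_2)$ with $c(\tilde\sigma)=0$. The span $X$ of its values is stable under $G_K$, hence under $\cG\times\Gamma$.

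The symmetric pairing $\langle(w,f),(w',f')\rangle=f(w')+f'(w)$ is non-degenerate on $X$. Indeed, $X$ projects onto both factors. If it is not the whole sum, it is the graph of an isomorphism $W\simeq W^*(1)$ taking $c_1$ to $c_2$. In that case $W$ is not symplectic, so the isomorphism is symmetric, and the claim follows.

For a character $\chi$ of $V$, let $e_\chi$ be the corresponding projector. Let $\cL\subset X$ be the $\cO$-span of all the $e_\chi c(g)$. It is a stable lattice, and we scale the pairing so that $\langle\cL,\cL\rangle=\cO(1)$.

Put $\eta=1$ if $\ell=2$, and $\eta=-1$ otherwise. Let $\cA$ be the $\Gamma$-module of $\Z_\ell$-valued functions $a$ on the non-trivial characters of $V$ with $a(\chi^{-1})=\eta\,a(\chi)$. We let $a$ act as $\sum_\chi a(\chi)e_\chi$, so that $\langle ay,y'\rangle=\eta\langle y,ay'\rangle$. Fix a primitive $\ell$-th root of unity $\zeta\in\cO$ and put $\omega=\zeta-1$. For $v\in V$ define $N_v\in\cA$ by
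$$\chi(v)=\zeta^{N_v(\chi)},\qquad N_v(\chi)^\ell=N_v(\chi).$$

Modulo $\ell$, the functions $N_v$ separate the non-trivial characters and have no common zero. So each $e_\chi$ with $\chi\ne1$ is a $\Z_\ell$-linear combination of non-empty products of the $N_v$. Hence there are $g,g'\in G_K$ and $v_1,\dots,v_k\in V$ such that
\begin{equation}\label{eq:unit}
b=\langle N_{v_1}\cdots N_{v_k}c(g),c(g')\rangle\quad\text{is a unit.}
\end{equation}
As $N_v^\ell=N_v$, we may increase $k$ by any multiple of $\ell-1$.

In each constituent choose a lattice that is stable under $G_K$ and the $e_\chi$. These lattices, together with $\cL$, will be called \emph{our lattices}. Choose $k_0$ such that $\omega^{k_0}$ kills the torsion of $\coker D_0$ for all of them. By Proposition \ref{prop:complex}(2), this condition does not depend on $S$. We make the following choices in order.
\begin{itemize}
\item Fix $k\ge k_0+6$ as in \eqref{eq:unit}, with $k$ even if $\ell=2$.
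\item Put $\Lambda=\cO[T]/(\ell^{2k},T^{2k})$. Fix $m\ge\max(e,2k)$ with $(1+T)^{\ell^m}=1$ in $\Lambda$.
\item Let $L$ be generated by $\mu_{\ell^m}$ over the field cut out by $\phi$. Enlarge $S$ so that the $S$-class group of $L$ is trivial.
\item Fix the modules $Y_\fp$ and the matrices $D_0$ for our lattices.
\end{itemize}

\subsection{A family of twists}\label{sec:family}
Call $\alpha\in L^\times$ \emph{permitted} if it is an $\ell^m$-th power at all places above $S$, and $\kappa_\alpha$ ramifies only above silent places that split completely in $L$. Then $\kappa_\alpha$ vanishes on the decomposition groups above $S$, so it defines a cohomology class relative to these groups. For $v\in V$, we obtain by corestriction a class
$$a=\Cor_{L/K}(\kappa_\alpha\otimes N_v)$$
relative to $S$. Concretely, this is a cocycle $a\colon G_K\to\cA/\ell^m$ together with elements $a_\fp\in\cA/\ell^m$ such that $a|_{G_\fp}=da_\fp$ for $\fp\in S$. If we use the same coset representatives to define $\xi(\alpha,v)$, then $\zeta^{a(\gamma)}$ acts as $\xi(\alpha,v)(\gamma)$ for all $\gamma\in G_K$.

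Suppose that we are given permitted elements $\alpha_{ij}$, for $1\le i\le r$ and $1\le j\le k$, and elements $v'_j\in V$. Let $a_{ij}$ be the class attached to $(\alpha_{ij},v'_j)$. Put
$$R=\cO[t_{ij}]/(t_{ij}^{\ell^m}-1),\qquad\iota(t_{ij})=t_{ij}^{-\eta},\qquad\epsilon_{ij}=t_{ij}-1.$$
Let $\gamma\in G_K$ act on $\cL\otimes R$ by $\big(\prod t_{ij}^{a_{ij}(\gamma)}\big)\gamma$, where $t^a=\sum_\chi t^{a(\chi)}e_\chi$. This is a deformation, trivialised at $\fp\in S$ by $\prod t_{ij}^{a_{ij,\fp}}$. Each operator $t_{ij}^a$ preserves the Hermitian extension of the pairing, so Proposition \ref{prop:complex}(3) applies. The same formula deforms our other lattices.

For $x\in\{0,1\}^{rk}$, the specialisation $t_{ij}\mapsto\zeta^{x_{ij}}$ is the twist by
$$\xi_x=\sum_{i,j}x_{ij}\,\xi(\alpha_{ij},v'_j).$$

\begin{proposition}\label{prop:leading}
For every $r$ one can choose the $\alpha_{ij}$ and $v'_j$ so that the following hold.
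\begin{enumerate}
\item Each $\xi_x$ satisfies condition (1) of Theorem \ref{thm:twist}.
\item For the lattice $\cL$, there is a $y\in P^1$ such that $Dy$ has augmentation zero and $f=\beta(Dy,y)$ has the following property. In $R/(\ell^{2k},\epsilon_{ij}^2)$, the coefficient of $\epsilon_{i_11}\cdots\epsilon_{i_kk}$ in $f$ is $\pm2b$ if $i_1=\dots=i_k$, and is $0$ otherwise.
\end{enumerate}
\end{proposition}

The proof is in Appendix \ref{app:leading}.

\subsection{Lowering the rank}\label{sec:drop}

\begin{proof}[Proof of Theorem \ref{thm:twist}]
For $z\in R$, let $z_x\in\Lambda$ be its image under $t_{ij}\mapsto1+x_{ij}T$. As a function of $x$, the coefficient of $T^d$ in $z_x$ has degree at most $d$. For $|I|=d$, its coefficient of $x^I$ is the coefficient of $\epsilon^I$ in $z\bmod(\ell^{2k},\epsilon_{ij}^2)$.

Let $P(x)$ be the list of the coefficients of $T,\dots,T^{k-1}$ in $(Dy)_x$ and in the matrices $D_x$ of all our lattices. It has degree at most $k-1$ and vanishes at $0$. It takes values in a finite $\ell$-group that does not depend on $r$. Write $f_x=\sum_df_d(x)T^d$, and apply Lemma \ref{lem:box} to $P$ and $f_k\bmod2\lambda$. For large $r$ we obtain an $x$ with
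\begin{equation}\label{eq:choice}
D_x\equiv D_0\bmod T^k,\qquad(Dy)_x\equiv0\bmod T^k,\qquad f_k(x)\not\equiv0\bmod2\lambda.
\end{equation}
We denote the specialisation $t_{ij}\mapsto\zeta^{x_{ij}}$ by a bar. Modulo $\omega^{2k}$ it is obtained by putting $T=\omega$. We estimate $\bar f$ in two ways.

First, $\bar D\equiv D_0\bmod\omega^k$ and $k>k_0$. So for each of our lattices, the non-zero elementary divisors of $D_0$ are among those of $\bar D$. By Proposition \ref{prop:complex}(2), no Selmer dimension increases under the twist by $\xi_x$. Their sum cannot decrease, so they are all unchanged. In particular, for $\cL$, the matrix $\bar D$ has no other non-zero elementary divisors, and all its non-zero ones divide $\omega^{k_0}$.

Let $y^\dagger$ be the linear form $\beta(\,\cdot\,,y)$ on $P^2$. By \eqref{eq:sym}, the entries of $y^\dagger D$ lie in the ideal generated by the $\iota$-conjugates of the entries of $Dy$. Thus $\bar y^\dagger\bar D$ and $\bar D\bar y$ are both divisible by $\omega^k$. Putting $\bar D$ in Smith normal form, we find that
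\begin{equation}\label{eq:small}
\bar f=\bar y^\dagger\bar D\bar y\in\omega^{2k-k_0}\cO\subset\omega^{k+2}\cO.
\end{equation}

Second, \eqref{eq:choice} shows that $f_x=f_kT^k+f_{k+1}T^{k+1}+\cdots$, where we now omit $x$ from the coefficients. If $\ell$ is odd, then $f_k$ is a unit and $\bar f\equiv f_k\omega^k\bmod\omega^{k+1}$. This contradicts \eqref{eq:small}.

If $\ell=2$, we use \eqref{eq:sym} once more. The term $h(Dy,Dy)_x$ is divisible by $T^{2k}$, so it is zero. Hence $f_x$ is invariant under $T\mapsto-T/(1+T)$. As $k$ is even, comparing coefficients of $T^{k+1}$ gives $2f_{k+1}=-kf_k$. Since $\omega=-2$,
$$\bar f\equiv2^k(f_k-2f_{k+1})=2^k(1+k)f_k\bmod2^{k+2}.$$
Here $1+k$ is odd, and $f_k\not\equiv0\bmod4$ by \eqref{eq:choice}. This again contradicts \eqref{eq:small}.
\end{proof}

\section{Applications}

Let $\phi\colon G_K\to G$ cut out the field $F$. The Kummer map embeds $A(F)\otimes\Q_\ell$ in $H^1_f(F,V_\ell A)$. It is an isomorphism if the Tate--Shafarevich group of $A/F$ is finite. As $A(F)_\C$ is self-dual, we get
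\begin{equation}\label{eq:MW}
\langle\rho\circ\phi,A(F)_\C\rangle\le\sum_Us(U\otimes\rho,\phi),
\end{equation}
with equality in the finite case. Here $U$ runs over the summands of $V_\ell A\otimes\cE$, with multiplicity.

For an elliptic curve there are two cases, by \cite{Fa}. If $\End_K(E)=\Z$, there is a single $U$, and $U\otimes\rho$ is symplectic exactly when $\rho$ is orthogonal. Otherwise there are two distinct characters $U$, exchanged by $U\mapsto U^*(1)$, and no constituent is symplectic.

\subsection{Solvable groups}
Write $\rk_2E/K$ for the $\Z_2$-corank of the $2^\infty$-Selmer group.

\begin{theorem}\label{thm:solvable}
Let $G\ne1$ be a finite solvable group, and let $E/K$ satisfy \eqref{H} for all $\ell$ dividing $|G|$. Let $S$ be a finite set of places. For each of the following statements, there are infinitely many $G$-extensions $F/K$, split completely at $S$, for which it holds. Here $\rho$ runs over the non-trivial irreducible representations of $G$.
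\begin{enumerate}
\item The multiplicity $\langle\rho,E(F)_\C\rangle$ is at most $1$, and is $0$ unless $\rho$ is orthogonal.
\item Suppose that $E$ has finite Tate--Shafarevich group over all solvable Galois extensions of $K$. Then the multiplicity is $1$ if $\rho$ is self-dual and $\dim\rho\cdot\rk E/K$ is odd, and is $0$ otherwise.
\item Suppose that $G$ has a normal Sylow $2$-subgroup. Then the multiplicity is at most $1$, and is $0$ unless $\rho$ is self-dual and $\dim\rho\cdot\rk_2E/K$ is odd.
\end{enumerate}
In each case one can also arrange that $E(F)=E(K)$ if all these multiplicities vanish.
\end{theorem}

\begin{proof}
It suffices to find one $F$ for each $S$, since any given field can be excluded by enlarging $S$. For each $\ell$ dividing $|G|$, add to $S$ the set of Lemma \ref{lem:witness}(1) for the trivial homomorphism. Every homomorphism that splits completely at $S$ is then independent for all these primes.

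(1) We use induction on $|G|$. The Fitting subgroup of a non-trivial solvable group is not contained in its Frattini subgroup \cite[III.4.2]{Hu}. So for some $\ell$ there are a normal $\ell$-subgroup $Q$ and a proper subgroup $H$ with $G=QH$. Let $\phi_0\colon G_K\to H$ be the surjection given by induction, with field $F_0$, and apply Theorem \ref{thm:main}. If $\rho$ is trivial on $Q$, then $\rho|_H$ is non-trivial and irreducible, and $\rho\circ\phi=\rho\circ\phi_0$, so its multiplicity is unchanged. The other $\rho$ are covered by Theorem \ref{thm:main}(3) and \eqref{eq:MW}.

If $\End_K(E)\ne\Z$, this argument makes all the multiplicities zero. In that case $\rk E/K$ is even, so (2) and (3) follow too. Assume from now on that $\End_K(E)=\Z$.

(2) We use the same induction. Let $\rho$ be orthogonal and non-trivial on $Q$. Equality holds in \eqref{eq:MW}, so
$$\langle\rho,E(F)_\C\rangle\equiv\langle\rho|_H,E(F_0)_\C\rangle\bmod2.$$
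The irreducible summands of $\rho|_H$ that are not self-dual occur in dual pairs. They contribute an even amount to the right side, and also to $\dim\rho$. By induction, each self-dual irreducible summand $\tau$, including the trivial one, contributes $\dim\tau\cdot\rk E/K$ modulo $2$. So the right side is congruent to $\dim\rho\cdot\rk E/K$. This proves (2), since a self-dual irreducible representation of odd dimension is orthogonal.

(3) Let $Q$ be the Sylow $2$-subgroup and $H$ a complement. As $|H|$ is odd, it has no non-trivial self-dual irreducible representation. So (1) gives $\phi_0\colon G_K\to H$ with no growth in rank. If $Q\ne1$, apply Theorem \ref{thm:main} with $\ell=2$. For orthogonal $\rho$, the restriction $\rho|_H$ is a sum of trivial representations and dual pairs. By Lemma \ref{lem:dual}, $s(U\otimes\rho,\phi_0)\equiv\dim\rho\cdot\rk_2E/K\bmod2$, as required.

For the last assertion, put a finite place $\fp$ in $S$, and let $t$ be the order of $E(K_\fp)_{\mathrm{tors}}$. Then $t$ kills $E(F)_{\mathrm{tors}}$. If the rank does not grow, then $gP-P$ is torsion for all $P\in E(F)$ and $g\in G$, so $tP\in E(K)$. Thus $P$ is defined over the finite Galois extension $K'=K(\frac1tE(K))$. If the Frobenius classes of the places in $S$ exhaust $\Gal(K'/K)$, then $F\cap K'=K$, and so $P\in E(K)$.
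\end{proof}

\begin{remark}
If $S$ contains the infinite places and the bad places of $E$, then $w(E/K,\rho)=w(E/K)^{\dim\rho}$ for self-dual $\rho$. So the multiplicities in (2) are the least that the parity conjectures allow. They have the form predicted by the minimalist conjecture for twists \cite[\S4]{CD}, in which the field is fixed and the curve varies.
\end{remark}

\begin{corollary}
Let $A/K$ be an abelian variety such that the centre of $\End_K(A)\otimes\Q$ is a product of CM fields. Let $G\ne1$ be a finite solvable group, and suppose that \eqref{H} holds for all $\ell$ dividing $|G|$. Then $A(F)=A(K)$ for infinitely many $G$-extensions $F/K$.
\end{corollary}

\begin{proof}
By \cite{Fa}, the centre acts on each isotypic component of $V_\ell A\otimes\cE$ through a single character. The Rosati involution is complex conjugation on the centre, so $U$ and $U^*(1)$ correspond to different characters. Hence no constituent is symplectic. The proofs of part (1) and of the last assertion of Theorem \ref{thm:solvable} now apply to $A$.
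\end{proof}

\subsection{Prescribed local behaviour}

\begin{theorem}\label{thm:local}
Let $\phi_0\colon G_K\to G$ be a surjection onto a finite group, with field $F_0$, and let $N\ne1$ be a nilpotent normal subgroup of $G$. For each $\ell$ dividing $|N|$, suppose that $E/K$ satisfies \eqref{H} and that $F_0\cap K(E[\ell^\infty])=K$. Let $S$ be a finite set of places. Then there are surjections $\phi\colon G_K\to G$, cutting out infinitely many fields $F$, such that
\begin{enumerate}
\item $\phi\equiv\phi_0\bmod N$, and $\phi$ is conjugate to $\phi_0$ on $G_\fp$ for each $\fp\in S$;
\item $w(E/K,\rho\circ\phi)=w(E/K,\rho\circ\phi_0)$ for every self-dual $\rho$;
\item if $\rho$ is irreducible and non-trivial on $N$, then $\langle\rho,E(F)_\C\rangle$ is at most $1$, and is $0$ unless $\rho$ is orthogonal.
\end{enumerate}
If the parity conjecture for twists holds, then a representation as in (3) occurs in $E(F)_\C$ exactly when it is self-dual with root number $-1$.
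\end{theorem}

\begin{proof}
Add to $S$ the sets of Lemma \ref{lem:witness}(1) for all $\ell$ dividing $|N|$, so that independence is preserved throughout. Apply Theorem \ref{thm:main} to the Sylow subgroups of $N$ in turn, each time enlarging $S$ to a suitable set. A given $\rho$ satisfies (3) after the last step at which it is non-trivial on the Sylow subgroup, and later steps do not change $\rho\circ\phi$.

In each step, the local root numbers on $S$ are unchanged. Outside $S$ the curve has good reduction, so the local root number is $(\det\rho\circ\phi)_\fp(-1)$; see \cite{Ro}. This is $1$ at an unramified place. At a Scholz place, the order of the character divides $2$ and is a power of $\ell$. So the character is trivial if $\ell$ is odd. If $\ell=2$, then $-1$ is a square in $K_\fp$. This proves (2).

Finally, we may choose $r$ in the proof of Theorem \ref{thm:main} as large as we like, and the resulting $\phi$ always ramifies outside $S$ if $S$ is large enough. To see this, add to $S$ places whose primes in $F_0$ generate its class group. The field cut out by a solution $\tilde\phi$ is an $\ell$-extension of $F_0$ in which all primes above $S$ split completely. So its Galois group over $F_0$ is generated by inertia groups outside $S$, and this group surjects onto the Sylow subgroup in question. Enlarging $S$ therefore gives infinitely many fields.
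\end{proof}

\appendix

\section{Kummer classes}\label{app:kummer}

\begin{proof}[Proof of Lemma \ref{lem:kummer}]
Let $\fq$ be any prime as in (1). By class field theory there is a $\pi\in L^\times$ which, modulo $\ell^m$-th powers, equals $u$ above $\Sigma$ and has divisor $\fq$ away from $\Sigma$. Consider two such pairs $(\fq,\pi)$ and $(\fq',\pi')$, which are either equal or lie over distinct places of $K$. Using the $\ell$-th power Hilbert symbol, define
$$[\pi,\pi']\colon\Gal(L/K)\setminus\{1\}\to\mu_\ell,\qquad g\mapsto(g\pi,\pi')_{\fq'}.$$
Its value at $g$ records the Frobenius of $\fq'$ in $L(\sqrt[\ell]{g\pi})$. We write such functions additively, and define an involution on them by $F^*(g)=g\cdot F(g^{-1})$. The symbol $(g\pi,\pi')$ is trivial away from $\fq'$ and $g\fq$. So the product formula gives
$$[\pi,\pi']=[\pi',\pi]^*.$$

Put $s=[\pi,\pi]$, so that $s=s^*$. We claim that $-s=F_s+F_s^*$ for some function $F_s$. This is clear for odd $\ell$. For $\ell=2$ we must show that $s(g)=0$ when $g$ has order $2$. Induce the quadratic character of $\pi$ from $L$ to $L^g$, and consider the second Stiefel--Whitney class of this real representation, in the Brauer group of $L^g$. Above $2\infty$ and the places ramified in $L/K$, the representation is the sum of the trivial character and another character, so the local invariant is zero. At the place below $\fq$, the invariant is $s(g)$. At all other places the representation is unramified, and the invariant is zero. The invariants sum to zero, which proves the claim. Fix one $F_s$ for each $s$ that occurs.

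We now choose pairs $(\fq,\pi)$ one at a time, and keep an ordered list of those with each value of $s$. The fields $L(\sqrt[\ell]{g\pi'})$, for earlier $\pi'$ and $g\in\Gal(L/K)$, are independent of each other and of $\Omega$, by their ramification at the primes $g\fq'$. By Chebotarev's theorem, we can therefore choose the next pair with any prescribed values of $[\pi',\pi]$. We prescribe
$$[\pi',\pi]=\begin{cases}F_s&\text{if $\pi'$ is last in the list for $s$,}\\F_s^*&\text{if $\pi'$ is first in the list for $s$ and this list has $\ell^m$ entries,}\\0&\text{otherwise.}\end{cases}$$
We then append $\pi$ to the list for $[\pi,\pi]$.

There are finitely many lists, so eventually one has $\ell^m+1$ entries $\pi_0,\dots,\pi_{\ell^m}$. Read the indices cyclically. Then $[\pi_{i-1},\pi_i]=F_s$, $[\pi_i,\pi_i]=s$ and $[\pi_{i+1},\pi_i]=F_s^*$, and all other $[\pi_{i'},\pi_i]$ vanish. These add up to zero, so $\alpha=\prod_i\pi_i$ satisfies (3). It satisfies (2) because $u^{\ell^m+1}$ equals $u$ modulo $\ell^m$-th powers.
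\end{proof}

\section{The leading term}\label{app:leading}

We prove Proposition \ref{prop:leading}, using the notation of \S\S\ref{sec:setup}--\ref{sec:family}. With $g,g'$ as in \eqref{eq:unit}, put
$$v'_1=g^{-1}v_1,\qquad v'_{k-2}=g'^{-1}v_{k-2},\qquad v'_j=v_j\text{ for all other }j.$$

Each $\alpha_{ij}$ will be a product of elements given by Lemma \ref{lem:kummer}. We always take $u=1$, let $\Sigma$ consist of $S$ and all places used so far, and include $K(A[\ell])$ in $\Omega$. We take $\gamma=\tilde\sigma\tau$, where $\tau\in[G_L,G_L]$ acts trivially on $A[\ell]$. Such a $\gamma$ is trivial on $L_\Sigma$, as the lemma requires.

The resulting elements are permitted. All conjugates of any one of them are $\ell^m$-th powers at the primes of all the others. In one direction this holds because $u=1$, and in the other because $\gamma$ is trivial on $L_\Sigma$. The discussion after Lemma \ref{lem:kummer} shows that $\xi_x\phi$ ramifies outside $S$ only at Scholz places of level $m\ge e$. Together with the choice of $S$, this proves part (1) of the proposition.

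\subsection*{The first $k-1$ columns}
As $c$ represents a Selmer class, it lifts to a class $y_0\in\tilde H^1(\cO)=\ker D_0$. Put
$$B=(\cO/\ell^{2k})[\epsilon_{ij}:j<k]/(\epsilon_{ij}^2),\qquad M=\cL\otimes B,$$
and let $J\subset B$ be the ideal generated by the $\epsilon_{ij}$. We choose the $\alpha_{ij}$ with $j<k$ so that $y_0\bmod\ell^{2k}$ lifts to $\tilde H^1(B)$.

We add one variable at a time. Suppose that we have a lift over the ring $B'$ on the earlier variables, with underlying global class $\tilde c$. Let $a$ be the relative class attached to a permitted $\alpha$. In the deformation over $B'[\epsilon]/(\epsilon^2)$, the action is multiplied by $1+\epsilon a$ and the local trivialisations by $1+\epsilon a_\fp$. So the obstruction to lifting further is the image of
\begin{equation}\label{eq:obstruction}
\pm\,a\cup\tilde c\in H^2_c(G_\Sigma,\cL\otimes B')
\end{equation}
in $\tilde H^2(B')$. This is additive in $\alpha$. The group $\tilde H^2(B')$ is finite and does not change when silent places are added.

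Take $|\tilde H^2(B')|$ successive elements from Lemma \ref{lem:kummer} with $\gamma=\tilde\sigma$. Here we choose $\Omega$ so that $c\bmod\ell^{2k}$ and the action on $\cL/\ell^{2k}$ factor through $\Gal(\Omega/K)$. By the pigeonhole principle, some non-empty subproduct has zero obstruction. We take it as the next $\alpha_{ij}$.

In the end we obtain $y_B\in\tilde H^1(B)$. Let $\tilde c\colon G_K\to M$ be its global cocycle, normalised by $\tilde c(\tilde\sigma)=0$. Then $\tilde c\equiv c$ modulo $(\ell^{2k},J)$. Let $\Sigma'$ consist of $S$ and the places used so far.

\subsection*{A governing cochain}
The operator $N_{v_k}$ commutes with the action of $G_L$ on $M$. So
$$\psi(\gamma_1,\gamma_2)=\langle N_{v_k}\tilde c(\gamma_1),\gamma_1\tilde c(\gamma_2)\rangle$$
is a $2$-cocycle on $G_L$, unramified outside $\Sigma'$, with values in the trivial module $B(1)$.

Its class is trivial at every place above $\Sigma'$. Above $\Sigma'\setminus S$, this is because $\tilde c$ is a local coboundary. Above $S$, the class of $\tilde c$ is a $B$-linear combination of classes in $H^1_f(L_w,\cL)$, and this group is isotropic and stable under $N_{v_k}$. The $S$-class group of $L$ is trivial, so the Hasse principle for the Brauer group gives
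$$\psi=dz$$
for a cochain $z\colon G_L\to B$ that is unramified outside $\Sigma'$.

\begin{lemma}\label{lem:commutator}
For each $i$ there is a $\tau_i\in[G_L,G_L]$ that acts trivially on $A[\ell]$ and on $M$, with $\tilde c(\tau_i)=0$ and
$$z(\tau_i)\equiv\pm2b\,\epsilon_{i1}\cdots\epsilon_{i,k-1}\bmod J^k.$$
\end{lemma}

\begin{proof}
We drop the index $i$. Let $G_K$ act affinely on $M$ by $p\mapsto\gamma p+\tilde c(\gamma)$. For $j<k$, choose a prime of $\alpha_j$, and a decomposition group there whose Frobenius acts on $M/JM$ by the same affine map as $\tilde\sigma$. This group fixes a point of $M$, since $\tilde c$ is a coboundary on it. The point lies in $JM$, because $0$ is the only fixed point of $\tilde\sigma$ on $M/JM$.

Let $s_j$ be an element of the inertia subgroup with $\kappa_{\alpha_j}(s_j)=1$. Its linear part is $1+\epsilon_jN_{v'_j}$. Replace $s_1$ by $gs_1g^{-1}$, and $s_{k-2}$ by $g's_{k-2}g'^{-1}$. Now each $s_j$ lies in $G_L$, is trivial on $A[\ell]$, and acts by
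$$p\mapsto p+\epsilon_jN_{v_j}(p-p_j),\qquad p_j\equiv\begin{cases}c(g)&j=1,\\c(g')&j=k-2,\\0&\text{otherwise}\end{cases}\quad\bmod JM.$$

The linear parts commute. The commutator of $s_j$ and $s_{j'}$ is the translation by $\pm\epsilon_j\epsilon_{j'}N_{v_j}N_{v_{j'}}(p_j-p_{j'})$. The commutator of $s_j$ with the translation by $p$ is the translation by $\epsilon_jN_{v_j}p$. So the elements
$$\tau'=[s_{k-3},[\dots[s_2,s_1]\dots]],\qquad\tau''=[s_{k-1},s_{k-2}]$$
act by translations. Up to sign and terms of higher order in $J$,
$$\tilde c(\tau')=\epsilon_1\cdots\epsilon_{k-3}\,N_{v_1}\cdots N_{v_{k-3}}c(g),\qquad\tilde c(\tau'')=\epsilon_{k-2}\epsilon_{k-1}\,N_{v_{k-2}}N_{v_{k-1}}c(g').$$

Put $\tau=[\tau',\tau'']$, so that $\tilde c(\tau)=0$. On the subgroup of $G_L$ that acts by translations, $\psi$ is bi-additive. Hence $z(\tau)=\pm\big(\psi(\tau',\tau'')-\psi(\tau'',\tau')\big)$. Since $\iota\epsilon_j=-\eta\epsilon_j$ in $B$, we have modulo $J^k$
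$$\psi(\tau',\tau'')\equiv\pm b\,\epsilon_1\cdots\epsilon_{k-1},\qquad\psi(\tau'',\tau')\equiv\eta(-\eta)^{k-3}\psi(\tau',\tau'').$$
The factor $\eta(-\eta)^{k-3}$ is $-1$ for odd $\ell$. It is also $-1$ for $\ell=2$, because $k$ is then even.
\end{proof}

\subsection*{The last column}
For each $i$ in turn, let $\alpha_{ik}$ be given by Lemma \ref{lem:kummer} with $\gamma=\tilde\sigma\tau_i$. We take $\Omega$ so large that $\tilde c$, $z$ and the action on $M$ factor through it. Note that $\tilde c(\gamma)=0$. On the closed subgroup generated by $\tilde\sigma$, the cochain $z$ is a homomorphism to an $\ell$-group, so $z(\tilde\sigma)=0$. Therefore $z(\gamma)=z(\tau_i)$.

The ring $R$ is now defined, and it surjects onto $\cO\times_{\cO/\ell^{2k}}B$. So there is a $y\in P^1$ lifting both $y_0$ and $y_B$. In particular, $Dy$ has augmentation zero.

Fix $i$, and pass to the quotient $B[\epsilon_{ik}]/(\epsilon_{ik}^2)$ of $R$. There $Dy$ is $\epsilon_{ik}$ times a representative of the obstruction \eqref{eq:obstruction}. Write $\kappa=\kappa_{\alpha_{ik}}$, and let $\operatorname{tr}$ denote the trace on $H^3_c$. The image of $f=\beta(Dy,y)$ is $\epsilon_{ik}$ times
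$$\pm\operatorname{tr}_K(a_{ik}\cup\tilde c\cup\tilde c)=\pm\operatorname{tr}_L(\kappa\cup\psi),$$
by the projection formula. In the last expression, $\kappa$ is a class relative to the places above $S$. The cocycle $\psi$ is a class relative to the places $\fq$ above $\Sigma\setminus S$, with local trivialisations $z_\fq$ obtained by writing $\tilde c$ as a local coboundary. As $\psi=dz$, this relative class is, up to sign, the boundary of the family of local classes $z-z_\fq$. Thus
$$\operatorname{tr}_L(\kappa\cup\psi)=\pm\sum_{\fq\mid\Sigma\setminus S}\inv_\fq\big(\kappa\cup(z-z_\fq)\big).$$

Above $\Sigma'$ the character $\kappa$ is trivial. At the remaining places $z-z_\fq$ is unramified, so only the $\ell^m+1$ primes where $\kappa$ ramifies contribute. At each of these we may choose the decomposition group to have Frobenius $\gamma$ in $\Gal(\Omega/L)$. Then $\tilde c$ vanishes on it, so $z_\fq=0$. As $\alpha_{ik}$ has valuation $1$ modulo $\ell^m$, the local invariant is $z(\gamma)$ up to a sign that is the same at every prime. Since $\ell^m=0$ in $B$, the image of $f$ is $\pm\epsilon_{ik}z(\tau_i)$. Part (2) of Proposition \ref{prop:leading} now follows from Lemma \ref{lem:commutator}. \qed

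\end{document}
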